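\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Tor{\mathbb T}
\def\Dom{\mathcal D}
\def\Hil{\mathcal H}
\def\J{\mathcal J}
\def\K{\mathcal K}
\def\Nn{\mathcal N}
\def\Oh{\mathcal O}
\def\Sing{\mathcal E}
\def\Ss{\mathcal S}
\def\a{\mathfrak a}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\open#1{\mathring{#1}}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\LinSpan}{span}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
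\title{Limiting orbits and spectral convergence under conic degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting behavior of the bounded part of the spectrum of an arbitrary selfadjoint elliptic family with smooth coefficients on closed manifolds that degenerate to a manifold with conic singularities. Nothing is assumed about the order, the indicial roots, or the zero modes and resonances of the shrinking piece, and the cones need not be exact. In the norm resolvent sense, the family approaches an orbit of a linear flow on a torus of selfadjoint extensions of the limiting cone operator, taken in a Hilbert space enlarged by finitely many dimensions. The spectrum converges if the critical indicial roots are real, in particular for Dirac operators and Hodge Laplacians. In general it is asymptotically quasiperiodic in the logarithm of the scale.
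\end{abstract}

\maketitle

\section{Introduction}

In \cite{Maz} Mazzeo proposed to study the spectrum of elliptic operators on smooth manifolds that develop a conic singularity. The operator on the singular limit often has many selfadjoint extensions, and the problem is to decide which of them, if any, the family selects. Theorem~\ref{Main} solves this problem for all selfadjoint elliptic families with smooth coefficients. The solution comes from the dynamics on Grassmannians that Gil, Krainer, and Mendoza developed in \cite{GKM} for another purpose, the expansion of the resolvent trace of a single cone operator.

Let $M$ and $Z$ be compact manifolds with the same boundary $Y$. Let $x$ and $w$ be boundary defining functions on $M$ and $Z$ such that $\{x<2\}$ and $\{w<2\}$ are collars $[0,2)\times Y$. For small $\eps>0$, glue $\{x>\eps/2\}\subset M$ to $\{w>\eps/2\}\subset Z$ by identifying the points $(x,y)$ and $(w,y)$ of the collars for which $xw=\eps$. The result is a closed manifold $M_\eps$, and we call the overlap its neck. The relation $xw=\eps$ extends $x$ and $w$ to uniformly bounded positive functions on $M_\eps$. Throughout the paper,
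\begin{equation*}
r=1/w=x/\eps,\qquad T=\log(1/\eps).
\end{equation*}
Fix Hermitian bundles over $M$ and $Z$ that are pulled back, on the collars, from one bundle over $Y$. Fix also positive $b$-densities that are equal on the collars to $|dx/x|$ and $|dw/w|$ times one density on $Y$. These data define $L^2_b(M_\eps)$. The bundles are omitted from the notation.

\begin{definition}\label{Admissible}
A family $A_\eps=x^{-m}P_\eps$, $m\geq 1$, is \emph{admissible} if $P_\eps$ is a differential operator of order $m$ on $M_\eps$, symmetric in $L^2_b(M_\eps)$, and the following holds. Over compact subsets of the interiors $\open M$ and $\open Z$ the coefficients of $P_\eps$ are smooth in $\eps\geq 0$. On the neck,
\begin{equation}\label{NeckForm}
P_\eps=\sum_{k=0}^m P_k(x,w)(x\partial_x)^k,\qquad P_k\in C^\infty\bigl([0,2)^2;\Diff^{m-k}(Y)\bigr),
\end{equation}
where $x\partial_x=r\partial_r$ is taken at fixed $\eps$. The limits of $P_\eps$ as $\eps\to0$, denoted $P$ on $M$ and $B$ on $Z$, are elliptic $b$-operators in the sense of \cite{Mel}.
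\end{definition}

For small $\eps$ the operator $A_\eps$ is elliptic, hence selfadjoint in $\Hil_\eps=x^{-m/2}L^2_b(M_\eps)$. Its limit on $M$ is the cone operator $A=x^{-m}P$, with minimal and maximal domains $\Dom_{\min}\subset\Dom_{\max}\subset x^{-m/2}L^2_b(M)$. The main examples come from metrics $g_\eps=x^2\bar g_\eps$, where the $b$-metrics $\bar g_\eps$ are smooth in the above sense and equal to $dx^2/x^2+g_Y$ at $x=w=0$. We call these \emph{conically degenerating metrics}. After the usual unitary identifications, their Gauss--Bonnet operators, spin Dirac operators, and Hodge Laplacians are admissible. So are perturbations of an elliptic operator by a shrinking potential $\eps^{-m}W(\eps,\,\cdot\,/\eps)$ with $W$ smooth, symmetric, and compactly supported.

The limit is described by the following objects, which are constructed in Section~\ref{sec:Models}. The indicial roots are the numbers $s$ for which $\hat I(s)=\sum_k P_k(0,0)s^k$ is not invertible on $Y$. A root is \emph{critical} if $|\Re s|<m/2$. The critical roots give a finite dimensional space $\Sing=\bigoplus\Sing_s\cong\Dom_{\max}/\Dom_{\min}$. The null solutions of $B$ that decay like $r^{-m/2}$ or faster, up to logarithms, give a finite dimensional Hilbert space $\Nn$. It accounts for the states that disappear into the singularity. There are explicit, asymptotically isometric maps
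\begin{equation*}
\J_\eps:\Hil=x^{-m/2}L^2_b(M)\oplus\Nn\to\Hil_\eps .
\end{equation*}
The selfadjoint linear relations $\A_L$ in $\Hil$ that extend $A_{\min}$ are parametrized by the Lagrangian subspaces $L$ of $\Ss=\Sing\oplus\Nn\oplus\Nn$. Each $\A_L$ is a selfadjoint operator with compact resolvent in $x^{-m/2}L^2_b(M)\oplus\Nn'$ for some subspace $\Nn'\subset\Nn$, and functions of $\A_L$ are extended by zero to $\Hil$. Finally, let $\a':\Ss\to\Ss$ be multiplication by $i\Im s$ on $\Sing_s$ and zero on $\Nn\oplus\Nn$.

\begin{theorem}\label{Main}
For every admissible family there is a subspace $L_\infty\subset\Ss$ such that all the spaces $L_t=e^{t\a'}L_\infty$, $t\in\R$, are Lagrangian and the following holds as $\eps\to0$.
\begin{enumerate}[$(i)$]
\item For every $\lambda\in\C\setminus\R$,
\begin{equation*}
\bigl\|(A_\eps-\lambda)^{-1}-\J_\eps(\A_{L_T}-\lambda)^{-1}\J_\eps^*\bigr\|\to0 .
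\end{equation*}
\item For every $\chi\in C_c(\R)$, $\Tr\chi(A_\eps)-\Tr\chi(\A_{L_T})\to0$.
\item The closure $\Tor$ of $\{L_t:t\in\R\}$ is an embedded torus of Lagrangian subspaces. The selfadjoint relations in $\Hil$ with compact resolvent that are limits of $A_\eps$, in the sense of $(i)$ along some sequence $\eps\to0$, are exactly the $\A_L$ with $L\in\Tor$.
\end{enumerate}
\end{theorem}

Part $(ii)$ says that in bounded intervals the eigenvalues of $A_\eps$, with their multiplicities, are asymptotic to those of $\A_{L_T}$. The space $L_\infty$ is computed by a finite procedure from the Taylor polynomial of degree $m$ of the family at $x=0$.

\begin{corollary}\label{Convergence}
If the critical roots are real, then $A_\eps$ converges in the sense of $(i)$ and $(ii)$ to a single $\A_{L_\infty}$. This is so for the Gauss--Bonnet operator, the spin Dirac operator, and the Hodge Laplacian in each degree of any conically degenerating family of metrics.
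\end{corollary}

Without a condition on the roots the spectrum can fail to converge, even if $A_\eps\geq0$ (Example~\ref{Flux}). In two cases the extension of $A$ that appears in the limit depends only on $B$. Let $D\subset\Sing$ be the space of asymptotic data of the null solutions of $B$, see \eqref{DefD}. Let $\a$ be the action of $x\partial_x$ on $\Sing$. By \cite[Proposition 3.3]{GKM} there is a subspace $D_\infty$ with $\dist(e^{t\a}D,e^{t\a'}D_\infty)\to0$ as $t\to\infty$.

\begin{theorem}\label{Split}
Suppose that $m=1$, or that $P_\eps-B$ vanishes to order $m+1$ at $x=0$. Then $L_\infty=D_\infty\oplus\Lambda$ with $\Lambda\subset\Nn\oplus\Nn$. Thus $\A_{L_t}$ is the direct sum of the selfadjoint extension of $A$ given by $e^{t\a'}D_\infty$ and a fixed selfadjoint relation $\Lambda$ in $\Nn$. In the second case $\Lambda$ is the zero operator.
\end{theorem}

Earlier work on spectral convergence in this setting concerns particular operators. Rowlett \cite{Row} treated the scalar Laplacian, for which the limit is the Friedrichs extension. The closest result is that of Ann\'e and Takahashi \cite{AT}. They found the limit spectrum of the Gauss--Bonnet operator when the two metrics are exact cones in the gluing region, allowing for resonances and including the additional zero eigenvalues. Theorem~\ref{Split} extends this description to all operators with exact necks and to all first order families. Determinants and analytic torsion were studied by Sher \cite{Sher} and by Guillarmou and Sher \cite{GS}, in the second case under a condition of Witt type. Limits of shrinking potentials and fields are known for Schr\"odinger operators \cite{AGHH,GH} and for planar Dirac operators \cite{Tam}. The results in \cite{AGHH} show that the limit can depend on the derivative of the family in $\eps$, so $B$ alone does not determine it in general.

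The general method of compound asymptotic expansions for singularly perturbed elliptic problems is due to Maz'ya, Nazarov, and Plamenevskij \cite{MNP}, and Nazarov \cite{Naz} related it to selfadjoint extensions that depend on the small parameter. Chesnel, Claeys, and Nazarov \cite{CCN} found a spectrum asymptotically periodic in $\log\eps$ for a rounded corner with one pair of imaginary roots. We know of no earlier result that identifies the limits of a general family, or that gives the convergence in Corollary~\ref{Convergence} without restrictions on the cross-section, the resonances, or the form of the neck.

The idea we take from \cite{GKM} is that a subspace moved by the dilation flow need not converge, but is always shadowed by an orbit on a torus, and that uniform estimates should be made in a frame adapted to this motion. Limits of Cauchy data under a linear flow appear also in Nicolaescu's work on long cylinders \cite{Nic}. In our problem the subspace being moved depends on $\eps$ as well, and the flow magnifies this dependence. The main task is to construct the subspace so that oscillating powers of $\eps$ enter only through the flow. We do not obtain a rate of convergence in Theorem~\ref{Main}.

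\medskip
The paper is organized as follows. Section~\ref{sec:Models} collects what we need about $A$ and $B$ and defines $\J_\eps$ and $\A_L$. Section~\ref{sec:Orbits} extends the shadowing result of \cite{GKM} to moving subspaces. In Section~\ref{sec:Solutions} we construct approximate solutions whose data form such a subspace of $\Ss$. In Section~\ref{sec:Resolvent} these solutions serve as test functions that identify the limits of the resolvent. The appendix contains the passage from resolvents to eigenvalues.

\section{The model operators}\label{sec:Models}

We write $(\cdot,\cdot)_b$ for the inner product of $L^2_b$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $\Hil_\eps$ or $\Hil$. Inner products are linear in the first argument. Let $\|u\|_{k,\alpha}=\|x^{-\alpha}u\|_{H^k_b(M_\eps)}$, where derivatives on the neck are measured by $x\partial_x$ and vector fields on $Y$. Thus
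\begin{equation*}
\|u\|=\|u\|_{0,-m/2},\qquad \|A_\eps u\|=\|P_\eps u\|_{0,m/2},\qquad \langle A_\eps u,v\rangle=(P_\eps u,v)_b.
\end{equation*}
The parameter $\eps$ is always small, and $C$ denotes constants independent of $\eps$. Fix a real cut-off function $\omega\in C_c^\infty([0,2))$ equal to $1$ on $[0,1]$. Multiplication by $\omega(w)$ transfers sections from $M$ to $M_\eps$, and multiplication by $\omega(x)$ transfers them from $Z$ to $M_\eps$. Taylor's formula in $x=\eps r$ gives, for sections $v$ on $Z$,
\begin{equation}\label{Taylor}
P_\eps(\omega(x)v)=\omega(x)\sum_{i=0}^m\eps^iB_iv+x^{m+1}Q_\eps v .
\end{equation}
Here $B_0=B$, $B_i\in r^i\Diff^m_b(Z)$, and the $Q_\eps$ are $b$-operators of order $m$ with uniformly bounded coefficients supported in the support of $\omega(x)$.

The inverse $\hat I(s)^{-1}$ is meromorphic, and there are finitely many roots in each vertical strip \cite{Mel}. Let $\Sing_s$ be the finite dimensional space of solutions of $\hat I(x\partial_x)d=0$ in $x^sC^\infty(Y)[\log x]$. Put
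\begin{equation*}
\Sing=\bigoplus_{|\Re s|<m/2}\Sing_s,\qquad \Sing^\flat=\bigoplus_{\Re s=-m/2}\Sing_s,\qquad \Sing'=\Sing\oplus\Sing^\flat,
\end{equation*}
and write $d=d^\circ+d^\flat$ for the components of $d\in\Sing'$. We write $d(x)$ or $d(r)$ according to the variable inserted in $d$. The operator $\a=x\partial_x$ on $\Sing'$ is equal on $\Sing_s$ to $s$ plus a nilpotent map, and $d(r)=(e^{T\a}d)(x)$. In particular,
\begin{equation}\label{FlowSize}
C^{-1}T^{-C}\eps^{-\Re s}|d|\leq|e^{T\a}d|\leq CT^C\eps^{-\Re s}|d|,\qquad d\in\Sing_s .
\end{equation}
Choose $0<\delta<1/8$ so that no root satisfies $0<|\Re s+m/2-j|\leq3\delta$ with $j\in\{0,\dots,m\}$, and set
\begin{equation*}
\beta=m/2-\delta,\qquad\gamma=m/2+\delta .
\end{equation*}

For every $\sigma\in\C$ the map
\begin{equation}\label{Onto}
\hat I(\sigma+\partial_\tau):C^\infty(Y)[\tau]\to C^\infty(Y)[\tau]
\end{equation}
is surjective. Indeed, the residue at $z=\sigma$ of $l!\,e^{(z-\sigma)\tau}(z-\sigma)^{-l-1}\hat I(z)^{-1}a$ is a preimage of $\tau^la$. Solving term by term with this right inverse, we get linear maps $U$ and $\Psi$ on $\Sing'$ such that for $d\in\Sing_s$,
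\begin{align*}
Ud&=d(x)+\sum_{j=1}^mU_jd,& U_jd&\in x^{s+j}C^\infty(Y)[\log x],\\
\Psi d&=d(r)+\sum_{k=1}^m\Psi_kd,&\Psi_kd&\in r^{s-k}C^\infty(Y)[\log r],
\end{align*}
and such that the expansions of $PUd$ and $B\Psi d$ contain no powers $x^{s+j}$, respectively $r^{s-j}$, with $j\leq m$.

We use the following standard facts. For the first three see \cite[Chapters 5 and 6]{Mel} and \cite{LM}. For the fourth see \cite[Section 1.3]{Les}, \cite{GM}, and \cite[Section 4]{GKM1}. Call a weight $\alpha\in\R$ regular if it is not the real part of a root.
\begin{enumerate}[(a)]
\item If $\alpha$ is regular, then $B:r^\alpha H^m_b(Z)\to r^\alpha L^2_b(Z)$ is Fredholm. Its range consists of the sections that are $b$-orthogonal to the null space of $B$ in $r^{-\alpha}H^m_b(Z)$.
\item If $\alpha<\alpha'$ are regular, then the index at $\alpha'$ exceeds the index at $\alpha$ by $\sum_{\alpha<\Re s<\alpha'}\dim\Sing_s$.
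\item Let $\alpha\in[-\gamma,\beta]$ be regular. If $u\in r^\beta H^m_b(Z)$ and $Bu\in r^\alpha L^2_b(Z)$, then $u=\omega(w)\Psi d+v$ with unique $d\in\bigoplus_{\alpha<\Re s<\beta}\Sing_s$ and $v\in r^\alpha H^m_b(Z)$.
\item $A_{\min}^*=A_{\max}$, the space $\Dom_{\max}$ is compactly embedded in $x^{-m/2}L^2_b(M)$, and $d\mapsto\omega(x)Ud$ induces an isomorphism $\Sing\to\Dom_{\max}/\Dom_{\min}$.
\end{enumerate}

Let $\K$ and $N$ be the null spaces of $B$ in $r^\beta H^m_b(Z)$ and $r^{-\beta}H^m_b(Z)$, and let $n=\dim N$. By (a) the indices at $\pm\beta$ are $\pm(\dim\K-n)$, so (b) gives
\begin{equation}\label{Dimension}
\dim\K=\tfrac12\dim\Sing+n .
\end{equation}
By (c), every $\psi\in\K$ has a unique decomposition
\begin{equation}\label{Decomposition}
\psi=\omega(w)\Psi d_0(\psi)+v_0(\psi),\qquad d_0(\psi)\in\Sing',\quad v_0(\psi)\in r^{-\gamma}H^m_b(Z),
\end{equation}
and $\psi\in N$ if and only if $d_0^\circ(\psi)=0$. We define
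\begin{equation}\label{DefD}
D=d_0^\circ(\K)\subset\Sing .
\end{equation}

Filter $N$ by the subspaces $N_{-1}\subset N_0\subset\cdots$, where $N_{-1}$ is the kernel of $d_0|_N$, and $N_l$ consists of the $\phi$ for which $d_0(\phi)$ has degree at most $l$ in the logarithm. Let $\phi_1,\dots,\phi_n$ be a basis adapted to this filtration. Let $l_i$ be the least $l$ with $\phi_i\in N_l$, and put $\nu_i=0$ if $l_i=-1$ and $\nu_i=l_i+1/2$ otherwise. Choose $f^1,\dots,f^n\in C_c^\infty(\open Z)$ with $(\phi_i,f^j)_b=\delta_{ij}$, and let $F=\LinSpan\{f^j\}$. On $M_\eps$ define
\begin{equation}\label{PhiPi}
\vp_i=\eps^{-m/2}T^{-\nu_i}\omega(x)\phi_i,\qquad \pi_\eps u=\bigl(\eps^{m/2}T^{\nu_i}(u,f^i)_b\bigr)_{i=1}^n\in\C^n .
\end{equation}
Then $\pi_\eps(\sum c_i\vp_i)=c$.

\begin{lemma}\label{Modes}
The Gram matrix of $\vp_1,\dots,\vp_n$ in $\Hil_\eps$ converges to a positive definite matrix. For each fixed $\eta>0$,
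\begin{equation*}
\|\vp_i\|_{L^2_b(x\geq\eta)}+\|P_\eps\vp_i\|_{0,-\beta}=\Oh(T^{-1/2}).
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{Decomposition}, $\phi_i$ is the sum of $\omega(w)d_0(\phi_i)(r)$ and an element of $r^{-\gamma}H^m_b(Z)$. If $l_i\geq0$, then
\begin{equation*}
d_0(\phi_i)(r)=\sum_{\mu\in\R}r^{-m/2+i\mu}\bigl(a_{i\mu}\log^{l_i}r+\text{lower powers of }\log r\bigr)
\end{equation*}
with finitely many nonzero terms. We have $\langle\vp_i,\vp_j\rangle=T^{-\nu_i-\nu_j}(r^m\omega(\eps r)^2\phi_i,\phi_j)_b$. If $l_i=l_j=-1$, this tends to $(r^m\phi_i,\phi_j)_b$. If exactly one of $l_i$, $l_j$ is $-1$, it tends to $0$. If $l_i,l_j\geq0$, substitute $\log r=T\theta$. The terms with different frequencies $\mu$ oscillate, and the limit is
\begin{equation*}
\sum_\mu\int_0^1\theta^{l_i+l_j}(a_{i\mu},a_{j\mu})_{L^2(Y)}\,d\theta .
\end{equation*}
The first block of the limit matrix is positive definite. A null vector $c$ of the last block satisfies $\sum_{l_i=l}c_ia_{i\mu}=0$ for all $l$ and $\mu$. Then $\sum_{l_i=l}c_i\phi_i\in N_{l-1}$, so $c=0$.

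Since $B\phi_i=0$, \eqref{Taylor} shows that $P_\eps\vp_i$ is $x$ times a uniformly bounded $b$-operator applied to $\eps^{-m/2}T^{-\nu_i}\phi_i$ on $\{x<2\}$. The term $d_0(\phi_i)$ contributes at most $CT^{-1/2}\|x^{1-\delta}\|_{L^2_b}$ to $\|P_\eps\vp_i\|_{0,-\beta}$. The other term contributes at most $C\eps^\delta\sup x^{1-2\delta}$. The same splitting bounds $\vp_i$ on $\{x\geq\eta\}$.
\end{proof}

Let $\Nn$ be $\C^n$ with the inner product given by the limit Gram matrix, and define
\begin{equation*}
\J_\eps(u,c)=\omega(w)u+\sum_ic_i\vp_i,\qquad(u,c)\in\Hil .
\end{equation*}
These maps are uniformly bounded. By Lemma~\ref{Modes} and the density of sections with compact support in $\open M$,
\begin{equation}\label{Isometric}
\langle\J_\eps\mathbf u,\J_\eps\mathbf v\rangle\to\langle\mathbf u,\mathbf v\rangle\quad\text{for all }\mathbf u,\mathbf v\in\Hil .
\end{equation}

For $\xi=(q,c,c')\in\Ss=\Sing\oplus\Nn\oplus\Nn$ let
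\begin{equation*}
\xi^{(1)}=(\omega(x)Uq,c)\in\Hil,\qquad\xi^{(2)}=\bigl(A(\omega(x)Uq),c'\bigr)\in\Hil .
\end{equation*}
By (d), the form $[\xi,\tilde\xi]=\langle\xi^{(2)},\tilde\xi^{(1)}\rangle-\langle\xi^{(1)},\tilde\xi^{(2)}\rangle$ is nondegenerate on $\Ss$. For a subspace $L\subset\Ss$ let
\begin{equation*}
\A_L=\bigl\{\bigl((u,0)+\xi^{(1)},(Au,0)+\xi^{(2)}\bigr):u\in\Dom_{\min},\ \xi\in L\bigr\}\subset\Hil\oplus\Hil .
\end{equation*}
Again by (d), $\A_L^*=\A_{L^\perp}$, where $L^\perp$ is the annihilator for $[\cdot,\cdot]$. So $\A_L$ is selfadjoint exactly when $L$ is Lagrangian, that is, $L=L^\perp$. Its resolvent is then compact, and a pair $(\mathbf u,\mathbf h)$ belongs to $\A_L$ if and only if
\begin{equation}\label{Membership}
\langle\mathbf h,(\zeta,0)\rangle=\langle\mathbf u,(A\zeta,0)\rangle\quad\text{and}\quad\langle\mathbf h,\xi^{(1)}\rangle=\langle\mathbf u,\xi^{(2)}\rangle
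\end{equation}
for all $\zeta\in C_c^\infty(\open M)$ and $\xi\in L$.

All the $\A_L$ contain $\A_{\{0\}}$ and lie in $\A_\Ss$, and these two differ by finitely many dimensions. Hence the orthogonal projection onto $\A_L$ is norm continuous in $L$. For Lagrangian $L$, two of the matrix entries of this projection are $(1+\A_L^2)^{-1}$ and $\A_L(1+\A_L^2)^{-1}$. It follows that the resolvent of $\A_L$ is norm continuous in $L$.

\section{Limiting orbits}\label{sec:Orbits}

Give $\Ss$ an inner product for which the spaces $\Sing_s$ and the two copies of $\Nn$ are mutually orthogonal, so that $e^{t\a'}$ is unitary. We measure distances in a Grassmannian of $\Ss$ by the norm of the difference of the orthogonal projections.

\begin{proposition}\label{Shadow}
Let $\Xi(T):\K\to\Ss$ be linear and injective for large $T$. Suppose that
\begin{equation}\label{RealScale}
e^{-T\a'}\Xi(T)=\sum_{(\sigma,\tau)}e^{\sigma T}T^\tau\,\Xi_{\sigma\tau},
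\end{equation}
a finite sum over pairs of real numbers. Then there is a subspace $L_\infty\subset\Ss$ such that
\begin{equation*}
\dist\bigl(\Xi(T)\K,\,e^{T\a'}L_\infty\bigr)\to0\quad\text{as }T\to\infty .
\end{equation*}
The set of limit points of $\Xi(T)\K$ is the closure of $\{e^{t\a'}L_\infty:t\in\R\}$, and it is an embedded torus.
\end{proposition}

For an exact orbit $e^{T\a}D$ this is the real case of \cite[Proposition 3.3]{GKM}, where it is proved by constructing a frame whose leading terms are independent. For a moving subspace it is convenient to extract the leading term from the Pl\"ucker vector instead.

\begin{proof}
Let $\psi_1,\dots,\psi_p$ be a basis of $\K$. The exterior product of the vectors $e^{-T\a'}\Xi(T)\psi_j$ is a finite sum $\sum e^{\sigma T}T^\tau z_{\sigma\tau}$ with $z_{\sigma\tau}\in\bigwedge^p\Ss$, and it is nonzero for large $T$. Let $(\sigma_0,\tau_0)$ be the lexicographically largest pair with $z_{\sigma_0\tau_0}\neq0$. After division by $e^{\sigma_0T}T^{\tau_0}$ the product converges to $z_{\sigma_0\tau_0}$. The Grassmannian is closed in projective space, so this vector represents a subspace $L_\infty$, and $e^{-T\a'}\Xi(T)\K\to L_\infty$. The first assertion follows because $e^{T\a'}$ is unitary.

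The closure $G$ of $\{e^{t\a'}:t\in\R\}$ in the unitary group is a compact connected abelian Lie group. The set of limit points of $e^{T\a'}$ as $T\to\infty$ is nonempty, closed, and invariant under every $e^{t\a'}$, so it is all of $G$. Thus the limit set of $\Xi(T)\K$ is the orbit $GL_\infty$. This orbit is an embedded copy of a quotient of $G$, hence a torus.
\end{proof}

\begin{remark}
It is essential that the exponents in \eqref{RealScale} be real. With complex exponents the leading part of the Pl\"ucker vector could be a trigonometric polynomial with zeros, and near those zeros it would not determine the subspace.
\end{remark}

\section{Approximate solutions}\label{sec:Solutions}

We now extend each $\psi\in\K$ to an approximate solution on $M_\eps$. The errors must be small compared with the data $\xi\in\Ss$ of the solution, even when cancellation makes $\xi$ much smaller than $\psi$.

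\begin{proposition}\label{Solutions}
There are linear maps $V_\eps:\K\to H^m(M_\eps)$ and $\Xi_\eps:\K\to\Ss$ such that $\Xi_\eps$, as a function of $T$, satisfies the hypotheses of Proposition~\ref{Shadow}, and the following holds. If $\psi\in\K$, $V=V_\eps\psi$, and $\xi=\Xi_\eps\psi=(q^\circ,c,c')$, then
\begin{equation}\label{SolA}
\|V-\J_\eps\xi^{(1)}\|+|\pi_\eps V-c|\leq CT^{-1/2}|\xi|,
\end{equation}
and for all $u\in H^m(M_\eps)$,
\begin{equation}\label{SolB}
\bigl|\langle A_\eps u,V\rangle-\bigl\langle u,\omega(w)A(\omega(x)Uq^\circ)\bigr\rangle-\langle\pi_\eps u,c'\rangle_\Nn\bigr|\leq CT^{-1/2}\|u\|\,|\xi| .
\end{equation}
\end{proposition}

The construction begins on the neck. By an \emph{expression of type $s$} we mean a finite sum
\begin{equation*}
R=r^s\sum_{l,l'}a_{ll'}(x,w,y)(\log r)^lT^{l'}
\end{equation*}
whose coefficients are smooth on $[0,2)^2\times Y$ and depend linearly on $d\in\Sing_s$. We regard $x$, $w$, $\tau=\log r$, and $T$ as independent variables. The operator $x\partial_x$ in \eqref{NeckForm} acts on $r^{-s}R$ as $x\partial_x-w\partial_w+s+\partial_\tau$, so $P_\eps$ preserves the type. Where $(x,w)$ lies in a compact subset of $[0,2)^2$, \eqref{FlowSize} gives
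\begin{equation}\label{TypeBound}
|R|\leq CT^Cr^{\Re s}|d|\leq CT^Cx^{\Re s}|e^{T\a}d| .
\end{equation}
The neck has length $\Oh(T)$, so integration over it only changes the power of $T$.

\begin{lemma}\label{Neck}
There are linear maps $\Phi_\eps:\Sing'\to C^\infty(M_\eps)$ with the following property. If $d\in\Sing_s\subset\Sing'$ and $q=e^{T\a}d$, then
\begin{align}
\Phi_\eps d&=\omega(x)\omega(w)\bigl(Uq+\Psi d-d(r)+xwR_1\bigr),\label{NeckA}\\
P_\eps\Phi_\eps d&=\omega(x)\sum_{i=0}^m\eps^ih_id+\omega(w)P(\omega(x)Uq)+x^{m+1}wR_2 .\label{NeckB}
\end{align}
Here $R_1$ and $R_2$ are of type $s$, and the coefficients of $R_2$ have compact support. Each $h_i$ is a polynomial in $T$ whose coefficients are linear maps $\Sing'\to r^{i-\gamma}L^2_b(Z)$, and $h_0d=B(\omega(w)\Psi d)$.
\end{lemma}

\begin{proof}
We look for $\sum_{j,k=0}^mx^jw^kr^sp_{jk}$ with $p_{jk}\in C^\infty(Y)[\tau,T]$. The terms with $j=0$ are defined to be those of $\Psi d$. The terms with $k=0$ are defined to be those of $Uq$. They have the required form because $q$ is $\eps^{-s}$ times a polynomial in $T$, while $\eps^{-s}x^s=r^s$ and $\log x=\tau-T$. The two definitions agree for $j=k=0$ since $q(x)=d(r)$.

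Apply $P_\eps$ to the sum. The Taylor coefficient of $x^jw^k$ in the result is $r^s\hat I(s+j-k+\partial_\tau)p_{jk}$ plus terms involving only the other $p_{j'k'}$ with $j'\leq j$ and $k'\leq k$. It vanishes for $k=0$ and for $j=0$ by the construction of $U$ and $\Psi$. By \eqref{Onto}, applied to each power of $T$, we can choose the remaining $p_{jk}$ recursively so that it vanishes for all $j,k\leq m$. Multiplying the sum by $\omega(x)\omega(w)$ defines $\Phi_\eps d$ and gives \eqref{NeckA}.

The expression $R=P_\eps\Phi_\eps d$ is of type $s$ with compactly supported coefficients. Let $R^{(i)}$, $i\leq m$, be its Taylor coefficients in $x$ at $x=0$. They vanish to order $m+1$ at $w=0$. Put $h_id=r^iR^{(i)}$, so that $x^iR^{(i)}=\eps^ih_id$. Since $\Re s-m-1<-\gamma$, we have $h_id\in r^{i-\gamma}L^2_b(Z)$, and $h_0d=B(\omega(w)\Psi d)$. The restriction of $R$ to $w=0$ is $P(\omega(x)Uq)$, which vanishes to order $m+1$ at $x=0$. Therefore $R$ minus the first two terms on the right of \eqref{NeckB} vanishes to order $m+1$ at $x=0$ and vanishes at $w=0$. It is thus divisible by $x^{m+1}w$.
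\end{proof}

\begin{proof}[Proof of Proposition~\ref{Solutions}]
\emph{The construction.} Start with $d_0=d_0(\psi)$ and $v_0=v_0(\psi)$ from \eqref{Decomposition}, and $f_0=0$. For $j=1,\dots,m$ we find $d_j\in\Sing'$, $v_j\in r^{j-\gamma}H^m_b(Z)$, and $f_j\in F$, linear in $\psi$ and polynomial in $T$, such that
\begin{equation}\label{Recursion}
\sum_{i=0}^j(h_id_{j-i}+B_iv_{j-i})=f_j .
\end{equation}
For $j=0$ this equation is $B\psi=0$. For $j\geq1$ it reads $B(\omega(w)\Psi d_j+v_j)=f_j-g_j$, where $g_j\in r^{j-\gamma}L^2_b(Z)$ is already known and $j-\gamma\leq\beta$. There is a unique $f_j\in F$ for which $f_j-g_j$ is $b$-orthogonal to $N$. By (a) the equation then has a solution in $r^\beta H^m_b(Z)$, and by (c) this solution has the required form. We do this for each power of $T$, with a fixed right inverse of $B$.

Put
\begin{equation*}
d=\sum_{j=0}^m\eps^jd_j,\qquad q=e^{T\a}d,\qquad f=\sum_{j=1}^m\eps^jf_j,\qquad V=\Phi_\eps d+\omega(x)\sum_{j=0}^m\eps^jv_j .
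\end{equation*}
Write $\psi=\phi+\psi'$, where $\phi=\sum a_i\phi_i$ and $a_i=(\psi,f^i)_b$. Define $c,c'\in\Nn$ by
\begin{equation}\label{Data}
c_i=\eps^{m/2}T^{\nu_i}a_i,\qquad(u,f)_b=\langle\pi_\eps u,c'\rangle_\Nn\ \text{ for all }u,
\end{equation}
and set $\xi=\Xi_\eps\psi=(q^\circ,c,c')$. If $f=\sum b_if^i$, then $c'$ is obtained by applying a fixed matrix to the vector $(\eps^{-m/2}T^{-\nu_i}b_i)_i$. The vectors $d$ and $f$ are polynomials in $\eps$ and $T$, and on $\Sing_s\subset\Sing$ the map $e^{-T\a'}e^{T\a}$ is $e^{T\Re s}$ times a polynomial in $T$. Hence \eqref{RealScale} holds.

\medskip
\emph{The size of the data.} The map $d_0^\circ$ vanishes on $N$ and is injective on the complement of $N$ that contains $\psi'$. Also $|d-d_0|\leq C\eps T^C|\psi|$. So $|\psi'|\leq C|d^\circ|+C\eps T^C|\psi|$, and $|\psi|\leq C(|a|+|d^\circ|)$. By \eqref{FlowSize} and the choice of $\delta$ we have $|d^\circ|\leq C\eps^{-m/2+3\delta}|q^\circ|$, and by \eqref{Data} we have $|a|\leq C\eps^{-m/2}|c|$. Therefore
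\begin{equation}\label{Lower}
|\psi|\leq C\eps^{-m/2}|\xi|,\qquad|\psi'|\leq C\eps^{-m/2+3\delta}|\xi| .
\end{equation}
In particular $\Xi_\eps$ is injective. Since $d_0(\phi)\in\Sing^\flat$, it also follows that
\begin{equation}\label{FlatA}
|d^\flat-d_0(\phi)|\leq C|\psi'|+C\eps T^C|\psi|\leq C\eps^{-m/2+3\delta}|\xi| .
\end{equation}
If $l_i\geq0$, then $|e^{T\a}d_0(\phi_i)|\leq C\eps^{m/2}T^{l_i}$ and $|a_i|=\eps^{-m/2}T^{-l_i-1/2}|c_i|$. If $l_i=-1$, then $d_0(\phi_i)=0$. With \eqref{FlowSize} and \eqref{FlatA} this gives
\begin{equation}\label{FlatB}
|q^\flat|\leq CT^{-1/2}|\xi| .
\end{equation}

In the rest of the proof we call a term \emph{negligible} if its norm is $\Oh(T^{-1/2}|\xi|)$. By \eqref{Lower}, this includes every term of size $\eps^\gamma T^C|\psi|$. We will also use that $\eps^lr^{l-\gamma}=\eps^\gamma x^{l-\gamma}$, and hence, for sections $g$ on $Z$ restricted to $\{x<2\}$,
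\begin{equation}\label{Transfer}
\|\eps^lg\|_{0,\alpha}\leq C\eps^\gamma\|r^{\gamma-l}g\|_{L^2_b(Z)}\quad\text{if }l\geq\gamma+\alpha .
\end{equation}

\medskip
\emph{Proof of \eqref{SolB}.} Compute $P_\eps V$ from \eqref{Taylor} and \eqref{NeckB}, and measure errors in the norm $\|\cdot\|_{0,m/2}$. By \eqref{Recursion}, the terms $\omega(x)\eps^{i+j}(h_id_j+B_iv_j)$ with $i+j\leq m$ add up to $f$. Those with $i+j\geq m+1$, and the terms $\eps^jx^{m+1}Q_\eps v_j$, have the form $\eps^lg$ with $l\geq m+1$ and $\|r^{\gamma-l}g\|_{L^2_b}\leq CT^C|\psi|$. They are negligible by \eqref{Transfer}. Since $\Re s\geq-m/2$, \eqref{TypeBound} gives
\begin{equation*}
x^{-m/2}|x^{m+1}wR_2|\leq CT^Cxw\,|q|=C\eps T^C|q|,
\end{equation*}
so these terms are negligible too. The section $P(\omega(x)Uq^\flat)$ has norm at most $C|q^\flat|$ in $x^{m/2}L^2_b(M)$, which is negligible by \eqref{FlatB}. Thus
\begin{equation*}
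\bigl\|P_\eps V-f-\omega(w)P(\omega(x)Uq^\circ)\bigr\|_{0,m/2}\leq CT^{-1/2}|\xi| .
\end{equation*}
Now \eqref{SolB} follows from $\langle A_\eps u,V\rangle=(u,P_\eps V)_b$ and \eqref{Data}.

\medskip
\emph{Proof of \eqref{SolA}.} We now measure errors in $\Hil_\eps$. The terms $\omega(x)\eps^jv_j$ with $j\geq1$ are negligible by \eqref{Transfer}. So is $\omega(x)v_0(\psi')$, whose norm is at most $C\eps^{m/2}|\psi'|$.

For a critical root $s$, \eqref{NeckA} has the form $\omega(x)\omega(w)(Uq+wR)$ with $R$ of type $s$. Since $wx^{\Re s+m/2}\leq C(xw)^{3\delta}=C\eps^{3\delta}$, \eqref{TypeBound} shows that $\Phi_\eps d^\circ$ equals $\omega(w)\omega(x)Uq^\circ$ up to a negligible term.

For the roots with $\Re s=-m/2$, write \eqref{NeckA} as
\begin{equation*}
\Phi_\eps d^\flat=\omega(x)\omega(w)\bigl(\Psi d^\flat+(Uq^\flat-q^\flat(x))+xwR_1\bigr).
\end{equation*}
The second and third terms have norms at most $C|q^\flat|$ and $C\eps T^C|q^\flat|$, so they are negligible. As a map from $\Sing^\flat$ to $\Hil_\eps$, $\omega(x)\omega(w)\Psi$ has norm at most $C\eps^{m/2}T^C$. By \eqref{FlatA} we may therefore replace $d^\flat$ by $d_0(\phi)$ in the first term. Up to negligible terms we are left with
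\begin{equation*}
\omega(w)\omega(x)Uq^\circ+\omega(x)\bigl(\omega(w)\Psi d_0(\phi)+v_0(\phi)\bigr)=\omega(w)\omega(x)Uq^\circ+\omega(x)\phi=\J_\eps\xi^{(1)} .
\end{equation*}

Finally, on the supports of the $f^i$ we have $x=\Oh(\eps)$, so $V-\psi$ has $L^2$ norm at most $C\eps T^C|\psi|$ there. Hence $|\pi_\eps V-c|\leq C\eps^{1+m/2}T^C|\psi|$, which is negligible.
\end{proof}

\section{Asymptotics of the resolvent}\label{sec:Resolvent}

Let $\eps$ run through a sequence tending to $0$. We say that $u_\eps\in\Hil_\eps$ \emph{converges} to $\mathbf u=(u_0,c)\in\Hil$ if
\begin{equation*}
\|u_\eps-\J_\eps\mathbf u\|\to0\quad\text{and}\quad\pi_\eps u_\eps\to c .
\end{equation*}
By \eqref{Isometric} this implies $\langle u_\eps,\J_\eps\mathbf v\rangle\to\langle\mathbf u,\mathbf v\rangle$ for all $\mathbf v\in\Hil$. The next lemma shows that $\Nn$ accounts for all the mass that a state of bounded energy can lose to the singularity.

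\begin{lemma}\label{Compactness}
If $\|u_\eps\|+\|A_\eps u_\eps\|$ is bounded, then $u_\eps$ has a convergent subsequence.
\end{lemma}

\begin{proof}
We first show that there is $\eta>0$ such that
\begin{equation}\label{Uniform}
\|u\|_{m,-\beta}\leq C\bigl(\|P_\eps u\|_{0,-\beta}+\|u\|_{L^2_b(x\geq\eta/2)}\bigr)\quad\text{if }\pi_\eps u=0 .
\end{equation}
By (a), $B$ is bounded below on the subspace of $r^{-\beta}H^m_b(Z)$ defined by $(v,f^i)_b=0$ for all $i$, since this is a closed complement of $N$. The section $v=\omega(x/\eta)u$ belongs to that subspace, and the weights $r^{-\beta}$ and $x^{-\beta}$ differ by a constant factor. Hence $\|v\|_{m,-\beta}\leq C\|Bv\|_{0,-\beta}$. On the support of $v$ the coefficients of $P_\eps-B$ are $\Oh(\eta)$. If $\eta$ is small and fixed, we may thus replace $B$ by $P_\eps$ in this estimate. The commutator $[P_\eps,\omega(x/\eta)]u$ and the section $u-v$ are supported in $\{x\geq\eta\}$. They are controlled by the interior elliptic estimate on $M$, which is uniform in $\eps$. This proves \eqref{Uniform}.

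Now write $u_\eps=\sum c_{\eps,i}\vp_i+u'_\eps$ with $c_\eps=\pi_\eps u_\eps$, so that $\pi_\eps u'_\eps=0$. By \eqref{Uniform} and Lemma~\ref{Modes},
\begin{equation*}
\|u'_\eps\|_{m,-\beta}\leq C+CT^{-1/2}|c_\eps|,\qquad|c_\eps|\leq C\|u_\eps-u'_\eps\|\leq C+C\|u'_\eps\|_{m,-\beta} .
\end{equation*}
So both quantities are bounded. Along a subsequence, $c_\eps\to c$ and, by Rellich's theorem, $u'_\eps\to u_0$ in $L^2_{\mathrm{loc}}(\open M)$ with $u_0\in x^{-\beta}L^2_b(M)$. For any $\eta'>0$, the parts of $u'_\eps$ and $\omega(w)u_0$ in $\{x\leq\eta'\}$ have norm at most $C\eta'^{\,\delta}$ in $\Hil_\eps$. Hence $\|u'_\eps-\omega(w)u_0\|\to0$.
\end{proof}

\begin{proposition}\label{Identification}
Suppose that $\Xi_\eps\K\to L$ along a sequence $\eps\to0$. Then $L$ is Lagrangian, and along this sequence
\begin{equation*}
\bigl\|(A_\eps-\lambda)^{-1}-\J_\eps(\A_L-\lambda)^{-1}\J_\eps^*\bigr\|\to0,\qquad\lambda\in\C\setminus\R .
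\end{equation*}
\end{proposition}

\begin{proof}
Given $\xi\in L$, choose $\psi_\eps\in\K$ with $\Xi_\eps\psi_\eps\to\xi$, and let $V^\xi_\eps=V_\eps\psi_\eps$. By \eqref{SolA}, $V^\xi_\eps$ converges to $\xi^{(1)}$. By \eqref{SolB}, whenever $u_\eps\in H^m(M_\eps)$ converges to $\mathbf u$,
\begin{equation}\label{Testing}
\langle A_\eps u_\eps,V^\xi_\eps\rangle\to\langle\mathbf u,\xi^{(2)}\rangle .
\end{equation}
Take $u_\eps=V^{\tilde\xi}_\eps$ with $\tilde\xi\in L$, and then exchange $\xi$ and $\tilde\xi$. Since $A_\eps$ is symmetric, we get $[\xi,\tilde\xi]=0$. So $L\subset L^\perp$. By \eqref{Dimension}, $\dim L=\frac12\dim\Ss$, and $L$ is Lagrangian.

Let $g_\eps\in\Hil_\eps$ be any unit vectors, and put $u_\eps=(A_\eps-\lambda)^{-1}g_\eps$. It suffices to show that every subsequence has a further subsequence along which
\begin{equation}\label{Goal}
\bigl\|u_\eps-\J_\eps(\A_L-\lambda)^{-1}\J_\eps^*g_\eps\bigr\|\to0 .
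\end{equation}
By Lemma~\ref{Compactness} we may assume that $u_\eps$ converges to some $\mathbf u$, and also that $\J_\eps^*g_\eps$ converges weakly to some $\mathbf g$. With $\mathbf h=\mathbf g+\lambda\mathbf u$ we have
\begin{equation*}
\langle A_\eps u_\eps,\J_\eps\mathbf v\rangle\to\langle\mathbf h,\mathbf v\rangle\quad\text{for all }\mathbf v\in\Hil .
\end{equation*}
If $\zeta\in C_c^\infty(\open M)$, then $\zeta=\J_\eps(\zeta,0)$ and $A_\eps\zeta=\J_\eps(A\zeta,0)+\Oh(\eps)$. This gives the first condition in \eqref{Membership}. Since $A_\eps u_\eps$ is bounded and $\|V^\xi_\eps-\J_\eps\xi^{(1)}\|\to0$, the left side of \eqref{Testing} tends to $\langle\mathbf h,\xi^{(1)}\rangle$. This gives the second condition. Therefore $\mathbf u=(\A_L-\lambda)^{-1}\mathbf g$. The resolvent of $\A_L$ is compact, so $(\A_L-\lambda)^{-1}\J_\eps^*g_\eps\to\mathbf u$ in norm, and \eqref{Goal} follows.
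\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $L_\infty$ be the subspace that Proposition~\ref{Shadow} associates with $\Xi_\eps$. The set of limit points of $\Xi_\eps\K$ is the torus $\Tor$. By Proposition~\ref{Identification}, every $L\in\Tor$ is Lagrangian and $\A_L$ is a limit of $A_\eps$ along some sequence.

Every sequence $\eps\to0$ has a subsequence along which $L_T$ converges to some $L\in\Tor$, and then also $\Xi_\eps\K\to L$. Along it, Proposition~\ref{Identification} and the continuity of the resolvent in $L$ give $(i)$. Lemma~\ref{Traces}, applied to $A_\eps$ and to $\A_{L_T}$, shows that both traces in $(ii)$ tend to $\Tr\chi(\A_L)$. This proves $(i)$ and $(ii)$.

Finally, suppose that $\A$ has compact resolvent and is a limit along a sequence. Pass to a subsequence as above. The compact operator $K=(\A-\lambda)^{-1}-(\A_L-\lambda)^{-1}$ satisfies $\|\J_\eps K\J_\eps^*\|\to0$. By \eqref{Isometric}, $\J_\eps^*\J_\eps K\J_\eps^*\J_\eps$ tends weakly to $K$. So $K=0$ and $\A=\A_L$, which completes the proof of $(iii)$.
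\end{proof}

\begin{proof}[Proof of Corollary~\ref{Convergence}]
If the critical roots are real, then $\a'=0$. For the Gauss--Bonnet and spin Dirac operators of a cone, $\hat I(s)=\Gamma(s+S)$ with $\Gamma$ an invertible bundle map and $S$ a selfadjoint elliptic operator on $Y$, see \cite{BS,Chou}. So all roots are real. The Hodge Laplacian is the square of the Gauss--Bonnet operator, so its roots are real translates of the roots of that operator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Split}]
We use the notation of the proof of Proposition~\ref{Solutions}. If $B_1=\dots=B_m=0$, then $p_{jk}=0$ and $h_j=0$ for $j\geq1$ in Lemma~\ref{Neck}. So $d_j$, $v_j$, and $f_j$ vanish for $j\geq1$. Hence $\Xi_\eps\K=e^{T\a}D\oplus\Nn\oplus0$ and $L_\infty=D_\infty\oplus\Nn\oplus0$.

Let $m=1$, and write $c'=c'(\phi)+c'(\psi')$. On $\Sing$ the norm of $e^{T\a}$ is at most $C\eps^{-1/2+3\delta}$, and $f$ is of order $\eps T^C$. By \eqref{Lower},
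\begin{equation*}
|q^\circ-e^{T\a}d_0^\circ(\psi')|+|c'(\psi')|\leq C\eps^{1/2+3\delta}T^C|\psi|+C\eps^{1/2}T^C|\psi'|\leq C\eps^{3\delta}T^C|\xi| .
\end{equation*}
Thus $\Xi_\eps\K$ is asymptotic to the range of $\psi\mapsto(e^{T\a}d_0^\circ(\psi'),c,c'(\phi))$. The first entry depends only on $\psi'$ and the other two only on $\phi$, so this range is $e^{T\a}D\oplus\Lambda_\eps$ with $\Lambda_\eps\subset\Nn\oplus\Nn$. Applying $e^{-T\a'}$ and passing to the limit gives $L_\infty=D_\infty\oplus\Lambda$. Both summands are Lagrangian because $L_\infty$ is.
\end{proof}

The torus need not reduce to a point, and positivity does not prevent oscillation.

\begin{example}\label{Flux}
On the circle $\R/2\pi\Z$, with coordinate $\theta\in(-\pi,\pi]$, let
\begin{equation*}
A_\eps=(-i\partial_\theta-\alpha_\eps)^2\geq0,\qquad\alpha_\eps(\theta)=\frac{\mu\,\omega(|\theta|)}{\sqrt{\theta^2+\eps^2}},\qquad\mu\in\R\setminus\{0\}.
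\end{equation*}
This family is unitarily equivalent to an admissible one with $m=2$. The set $Y$ consists of two points, $x=|\theta|$ on the neck, and the roots are $\pm\frac12\pm i\mu$. The eigenvalues are $(k-\frac1{2\pi}\int\alpha_\eps\,d\theta)^2$, $k\in\Z$, and $\int\alpha_\eps\,d\theta=2\mu T+\mathrm{const}+o(1)$. So the spectrum has no limit. For a direct sum of such families with rationally independent values of $\mu$, it is not even asymptotically periodic in $T$.
\end{example}

\appendix
\section{Eigenvalues in varying Hilbert spaces}

Convergence of operators compared through identification maps is a standard notion, see \cite{Post}. We include the following lemma because our maps $\J_\eps$ are asymptotically isometric only in the weak sense \eqref{Isometric}.

\begin{lemma}\label{Traces}
Let $J_\nu:\Hil\to\Hil_\nu$ be uniformly bounded, with $J_\nu^*J_\nu\to1$ weakly. Let $A_\nu$ and $\A$ be selfadjoint relations with compact resolvents in $\Hil_\nu$ and $\Hil$. If
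\begin{equation*}
\|(A_\nu\mp i)^{-1}-J_\nu(\A\mp i)^{-1}J_\nu^*\|\to0,
\end{equation*}
then $\Tr\chi(A_\nu)\to\Tr\chi(\A)$ for all $\chi\in C_c(\R)$.
\end{lemma}

\begin{proof}
If $K$ and $K'$ are compact, then $K(J_\nu^*J_\nu-1)K'\to0$ in norm. Hence the functions $\chi\in C_0(\R)$ for which $\|\chi(A_\nu)-J_\nu\chi(\A)J_\nu^*\|\to0$ form a closed algebra. It contains $(\,\cdot\,\mp i)^{-1}$, so it is all of $C_0(\R)$ by the Stone--Weierstrass theorem.

Let $\chi\geq0$. The nonzero eigenvalues of $J_\nu\chi(\A)J_\nu^*$ are those of $\chi(\A)^{1/2}J_\nu^*J_\nu\chi(\A)^{1/2}$, and this operator tends to $\chi(\A)$ in norm. By the min-max principle, for each $j$ the $j$-th eigenvalue of $\chi(A_\nu)$ tends to that of $\chi(\A)$. If $\chi$ has compact support, apply this also to a nonnegative function in $C_c(\R)$ that equals $1$ on the support of $\chi$. It follows that the rank of $\chi(A_\nu)$ is bounded, so the traces converge. The general case follows by linearity.
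\end{proof}

\end{document}
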